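\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}

\title[Schur indices]{On the Schur indices of a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a complex function field of transcendence degree at least $3$ is determined by its Brauer group together with the Schur index. The $\ell$-primary part for a single prime $\ell$ suffices. The bound $3$ is the best possible.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

The Brauer group $\Br K$ classifies the finite-dimensional central division algebras over a field $K$. The Schur index $\ind\alpha$ of a class $\alpha$ is the square root of the dimension of the corresponding division algebra. It is natural to ask how much these algebras remember about $K$.

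By a function field we mean a finitely generated extension of $\C$. For such a field the abstract group remembers almost nothing. It is divisible by the Merkurjev--Suslin theorem \cite{MS}, and in any transcendence degree $\geq2$ it is a direct sum of continuum many copies of $\Q/\Z$. The birational invariants extracted from $\Br K$, as in the work of Artin and Mumford \cite{AM}, use the valuations of $K$ as additional input. In transcendence degree $2$ the index does not help either, because de Jong \cite{dJ} proved that it equals the order of the class.

We show that in higher dimension the index remembers everything. Fix a prime number $\ell$ and write $\Br K\{\ell\}$ for the $\ell$-primary subgroup of $\Br K$.

\begin{theorem}\label{t1}
Let $K$ and $F$ be function fields, with $K$ of transcendence degree at least $3$. Let
\[
\Phi:\Br K\{\ell\}\to\Br F\{\ell\}
\]
be a group isomorphism such that $\ind\Phi(\alpha)=\ind\alpha$ for all $\alpha$. Then $\Phi=u\,j_*$ for a unique unit $u\in\Z_\ell^\times$ and a unique field isomorphism $j:K\to F$.
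\end{theorem}

Conversely, every map $u\,j_*$ preserves the index. Since $\C^\times$ is the maximal divisible subgroup of $K^\times$, the isomorphism $j$ restricts to an automorphism of $\C$, possibly a non-trivial one. Thus $(\Br\C(X),\ind)$ is a complete birational invariant of a variety $X$ of dimension at least $3$, up to conjugation by $\mathrm{Aut}(\C)$. In particular, it decides whether $X$ is rational. By de Jong's theorem, the same invariant takes a single value on all surfaces. We have not found the question with the index treated in the literature.

The closest results belong to Bogomolov's program \cite{Bo} of recovering a function field from
\[
H^1(K)=\varprojlim K^\times/(K^\times)^{\ell^n}
\]
and its cup product. It was carried out over algebraic closures of finite fields by Bogomolov and Tschinkel \cite{BT1} and by Pop \cite{Pop}. Over other ground fields there are reconstruction theorems which start from integral Milnor $K$-theory \cite{BT2, CP}, or from cohomology enriched with rational subgroups or a mixed Hodge structure \cite{To1, To2}. In all of these a group in degree one is part of the data. In Theorem~\ref{t1} only a group in degree two is given, and most of our work goes into recovering $H^1$. Let $H^2(K)=\varprojlim\Br K[\ell^n]$, and write $\Phi$ also for the induced map $H^2(K)\to H^2(F)$.

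\begin{theorem}\label{t2}
Under the hypotheses of Theorem~\ref{t1}, there are an isomorphism $\sigma:H^1(K)\to H^1(F)$ of $\Z_\ell$-modules and a unit $c\in\Z_\ell^\times$ such that
\[
\Phi(a\cup b)=c\,\sigma a\cup\sigma b\qquad(a,b\in H^1(K)).
\]
\end{theorem}

Our proofs use Lefschetz theorems, some Hodge theory and the uncountability of $\C$. We expect that these are needed only for the method.

\begin{conjecture}
Theorem~\ref{t1} holds over all algebraically closed fields of characteristic different from $\ell$, where $j$ is an isomorphism of perfect closures, unique up to Frobenius twists.
\end{conjecture}

Here is the plan of the paper. Section~\ref{s2} derives from the index a constraint on residues. Section~\ref{s3} classifies the bilinear maps obeying this constraint. Section~\ref{s4} uses the classification to describe $\Phi$ along one divisor. In Section~\ref{s5}, we take this divisor to be a generic hyperplane section and prove Theorem~\ref{t2}. In Section~\ref{s6}, we construct $j$ from $\sigma$.

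\section{Residues and indices}\label{s2}

This section fixes notation and contains the only property of the index that we need.

We identify $\mu_{\ell^n}$ with $\Z/\ell^n$ by means of $\exp(2\pi i/\ell^n)$. For any field $E\supset\C$, the $\Z_\ell$-modules $H^1(E)$ and $H^2(E)$ are torsion-free and $\ell$-adically separated. Their reductions mod $\ell^n$ are $E^\times/(E^\times)^{\ell^n}$ and $\Br E[\ell^n]$. We call a submodule \emph{dense} if it surjects onto the reduction mod $\ell$, and hence mod every $\ell^n$. The cup product $H^1(E)\times H^1(E)\to H^2(E)$ is alternating, and its values span a dense submodule by \cite{MS}. An element of $E^\times$ and its class in $H^1(E)$ are written with the same letter. As $H^1(E)$ consists of the continuous $\Z_\ell$-valued characters of the absolute Galois group, it injects into $H^1(E')$ for every finitely generated extension $E'/E$.

Let $x_n\in\Br E[\ell^n]$ be the reduction of $x\in H^2(E)$. We say that $x$ is \emph{small} if $\ind x_n$ divides $\ell^n$ for every $n$. Cup products are small, being represented by cyclic algebras. Smallness is preserved by field extension, by $\Phi$ and by $\Phi^{-1}$.

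Each $x\in H^2(M((t)))$ is uniquely of the form $y+t\cup\chi$ with $y\in H^2(M)$ and $\chi\in H^1(M)$. The class $\chi$ is the residue of $x$.

\begin{lemma}\label{l21}
Suppose that $x=y+t\cup\chi$ is small and $\chi\neq0$. Then $y$ vanishes over every extension $M'/M$ over which $\chi$ vanishes.
\end{lemma}

\begin{proof}
Let $\ell^s$ be the largest power of $\ell$ dividing $\chi$. For $n>s$, the reduction of $\chi$ mod $\ell^n$ defines a cyclic extension $M_n/M$ of degree $\ell^{n-s}$. The Nakayama--Witt formula \cite[Theorem 5.15]{JW} says that
\[
\ind x_n=[M_n:M]\cdot\ind\,(y_n)_{M_n}.
\]
So the last factor divides $\ell^s$, and $y_{n-s}=\ell^sy_n$ vanishes over $M_n$. The field $M_n$ embeds in $M'$ over $M$, and $n$ is arbitrary.
\end{proof}

Each $x\in H^2(N((t_2))((t_1)))$ is uniquely of the form
\begin{equation}\label{e21}
x=z+t_1\cup\chi_1+t_2\cup\chi_2+\omega\,t_1\cup t_2,
\end{equation}
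where $z\in H^2(N)$, $\chi_i\in H^1(N)$ and $\omega\in\Z_\ell$.

\begin{proposition}\label{p22}
If the class \eqref{e21} is small and $\omega=0$, then $\chi_1$ and $\chi_2$ are linearly dependent.
\end{proposition}

\begin{proof}
We may assume $\chi_1\neq0$. Let $N'$ be the $\Z_\ell$-extension of $N$ defined by $\chi_1$. Lemma~\ref{l21} with $M'=N'((t_2))$ shows that $\chi_2$ vanishes over $N'$. Hence $\chi_2\in\Q_\ell\chi_1$.
\end{proof}

It follows that a function field of transcendence degree at least $3$ has classes which are not small. In lower dimension all classes are small, by the theorems of Tsen and de Jong. So the field $F$ in Theorem~\ref{t1} also has transcendence degree at least $3$, and the roles of $K$ and $F$ are symmetric.

Next, let $X$ be a smooth projective variety. For a prime divisor $D$, we write $v_D$ and $\partial_D$ for the residue maps on $H^1(\C(X))$ and $H^2(\C(X))$. If the residue of $x$ vanishes, then $x|_D$ is its specialization over $\C(D)$. Thus $\partial_D(a\cup b)=v_D(a)\,b|_D$ when $v_D(b)=0$. The same notation is used mod $\ell^n$. We need three standard facts. For the first two see \cite{BO, CT}, and for the third see \cite[Part II, \S\S1.2, 5.1]{GM}.

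\begin{itemize}
\item[(P)] A class mod $\ell^n$ has finitely many non-zero residues. It has none along the prime divisors of an open set $U\subset X$ if and only if it lies in $H^1(U,\Z/\ell^n)$, respectively $\Br U$. Residues commute with restriction to transversal subvarieties.
\item[(G)] If $P\in X$ has codimension $2$ and $x\in\Br\C(X)[\ell^n]$, then
\[
\sum_{D\ni P}\ord_P(\partial_Dx)=0\quad\text{in }\Z/\ell^n.
\]
\item[(L)] Let $U$ be a smooth connected quasi-projective variety of dimension at least $2$ and $\Pi$ a general hyperplane. Then $U\cap\Pi$ is smooth and connected, and $H^1(U,\Z/\ell^n)\to H^1(U\cap\Pi,\Z/\ell^n)$ is injective. It is bijective if $\dim U\geq3$.
\end{itemize}

By (P) and the Kummer sequence, the classes in $H^2(\C(X))$ without residues form the finitely generated module
\[
T(X)=\varprojlim\Br X[\ell^n]\cong\bigl(H^2(X,\Z)/\mathrm{NS}(X)\bigr)\otimes\Z_\ell.
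\]

\section{Decomposable bivectors}\label{s3}

This section is linear algebra over $\Q_\ell$. Vector spaces may have infinite dimension. A statement holds for general vectors if it holds outside the zero set of a non-zero polynomial function. For a linear form $\kappa$ and a linear map $\eta$, we put $(\kappa\wedge\eta)(a,b)=\kappa(a)\eta(b)-\kappa(b)\eta(a)$.

\begin{proposition}\label{p31}
Let $\omega:V\times V\to\Q_\ell$ and $\chi_1,\chi_2:V\times V\to H$ be alternating bilinear maps. Suppose that
\begin{enumerate}
\item $\chi_1(a,b)$ and $\chi_2(a,b)$ are linearly dependent whenever $\omega(a,b)=0$;
\item for some linear map $\pi:H\to\Q_\ell^3$, the values of $(\omega,\pi\chi_1,\pi\chi_2)$ span $\Q_\ell^7$.
\end{enumerate}
Then there are $\gamma\in\Q_\ell^\times$, linear forms $\kappa_1,\kappa_2$ on $V$ and a linear map $\eta:V\to H$ such that
\[
\omega=\gamma\,\kappa_1\wedge\kappa_2,\qquad\chi_1=\gamma\,\kappa_1\wedge\eta,\qquad\chi_2=\gamma\,\kappa_2\wedge\eta.
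\]
Moreover, $(\kappa_1,\kappa_2,\pi\eta):V\to\Q_\ell^5$ is surjective.
\end{proposition}

We deduce this from a variant of the classical theorems of Chow \cite{Ch} and Westwick \cite{We}.

\begin{lemma}\label{l32}
Let $\Theta:V\times V\to\Lambda^2U$ be an alternating bilinear map whose values are decomposable. Suppose that their span has dimension at least $7$ and is not contained in $u\wedge U$ for any $u\in U$. Then $\Theta(a,b)=\gamma\,\psi a\wedge\psi b$ for a scalar $\gamma\neq0$ and a linear map $\psi:V\to U$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p31}]
The biquadratic map $\chi_1(a,b)\wedge\chi_2(a,b)\in\Lambda^2H$ vanishes wherever $\omega$ does. Let $V_0\subset V$ be finite-dimensional with $\omega|_{V_0}\neq0$. On $V_0\times V_0$, the function $\omega$ is an isotropic quadratic form of rank at least $4$. It is irreducible, and its rational zeros are Zariski dense in the quadric. Therefore
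\[
\chi_1(a,b)\wedge\chi_2(a,b)=\omega(a,b)\,z(a,b)
\]
for a unique bilinear map $z$, which is alternating. By uniqueness, $z$ is defined on all of $V$. Put $U=\Q_\ell t_1\oplus\Q_\ell t_2\oplus H$ and
\[
\Theta=z+t_1\wedge\chi_1+t_2\wedge\chi_2+\omega\,t_1\wedge t_2.
\]
Where $\omega\neq0$, we have $\Theta=\omega^{-1}(\omega t_1-\chi_2)\wedge(\omega t_2+\chi_1)$. So $\Theta\wedge\Theta$ vanishes identically and all values are decomposable.

Under the map $U\to\Q_\ell^5$ given by $\pi$, the span of these values has an image of dimension at least $7$, whereas $u\wedge U$ has an image of dimension at most $4$. So Lemma~\ref{l32} applies, and we write $\psi=\kappa_1t_1+\kappa_2t_2+\eta$. The last assertion holds because $\dim\Lambda^2\Q_\ell^4<7$.
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{l32}]
We use the following elementary fact twice: if linear maps $f,g$ have linearly dependent values at each vector and $g$ has rank at least $2$, then $f$ is a multiple of $g$.

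Suppose that the maximal rank $r$ of the maps $\Theta(a,-)$ is at most $3$, and let $a$ attain it. If $\Theta(a,b)=0$, then $\Theta(e,b)\in\Theta(a,V)$ for every $e$. Otherwise $\Theta(a+se,-)$ would have larger rank for a general scalar $s$. Hence the values of $\Theta$ span at most $r+\binom r2\leq6$ dimensions, which is excluded. So $\dim\Theta(a,V)\geq4$ for general $a$.

Planes which meet pairwise in lines either share a line or lie in a $3$-dimensional space. So for such $a$ there is a unique line $p(a)\subset U$ with $\Theta(a,V)\subset p(a)\wedge U$. By hypothesis $p$ is not constant. Choose such vectors $a_1,a_2$ with distinct lines $p(a_i)=\Q_\ell u_i$, and write
\[
\Theta(a_i,b)=u_i\wedge\psi_i(b),\qquad\psi_i:V\to U/\Q_\ell u_i.
\]
The induced maps $\bar\psi_i:V\to U/\langle u_1,u_2\rangle$ have rank at least $3$. For general $b$, the plane $\Pi_i=\langle u_i,\psi_i(b)\rangle$ contains $p(b)$ and meets $\langle u_1,u_2\rangle$ only in $\Q_\ell u_i$. It follows that
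\[
p(b)\not\subset\langle u_1,u_2\rangle,\qquad\Pi_i=\Q_\ell u_i+p(b),\qquad\Pi_1\cap\Pi_2=p(b).
\]
Thus $\bar\psi_1(b)$ and $\bar\psi_2(b)$ are dependent for general $b$, hence for all $b$. After rescaling $u_2$ we have $\bar\psi_1=\bar\psi_2$, so $\psi_1$ and $\psi_2$ have a common linear lift $\psi:V\to U$.

For general $b$ we get $\psi b\in\Pi_1\cap\Pi_2=p(b)$. Hence $\psi b\wedge\Theta(a,b)=0$ identically, and likewise $\psi a\wedge\Theta(a,b)=0$. For $\psi a\neq0$, the elementary fact now gives $\Theta(a,-)=\gamma(a)\,\psi a\wedge\psi(-)$. By antisymmetry, $\gamma(a)=\gamma(b)$ whenever $\psi a\wedge\psi b\neq0$. So $\gamma$ is constant, and the formula extends to all $a$ by linearity.
\end{proof}

\section{The residue along a divisor}\label{s4}

From here on, $\Phi$ is as in Theorem~\ref{t1} and $X$ is a smooth projective model of $F$. We put
\[
A=H^1(K),\qquad\theta(a,b)=\Phi(a\cup b)\in H^2(F).
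\]
The values of $\theta$ are small and span a dense submodule. We now show that near one divisor $\theta$ behaves like a cup product.

\begin{proposition}\label{p41}
Let $Y\subset X$ be a smooth prime divisor. There are a surjective linear form $\kappa:A\to\Z_\ell$, a linear map $\psi:\ker\kappa\to H^1(\C(Y))$ and $c\in\Z_\ell$ with the following properties. For $e\in A$, $a,b\in\ker\kappa$ and every prime divisor $Z\subset Y$,
\begin{enumerate}
\item $\partial_Y\theta(e,a)=\kappa(e)\,\psi a$;
\item $\partial_Z(\theta(a,b)|_Y)=c\,\partial_Z(\psi a\cup\psi b)$;
\item if $\psi a=0$, then $\partial_Z(\theta(e,a)|_Y)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
First, we fix $Z$ and put $N=\C(Z)$. Parameters $t_1,t_2$ for the flag $X\supset Y\supset Z$ give embeddings $F\subset\C(Y)((t_1))\subset N((t_2))((t_1))$. Expanding $\theta$ as in \eqref{e21}, we obtain alternating maps $\omega,\chi_1,\chi_2$ on $A$.

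Since $\dim Z\geq1$, three distinct discrete valuations of $N$ give a map $\pi:H^1(N)\to\Z_\ell^3$, which sends $N^\times$ onto $\Z^3$. Consider the symbols $t_1\cup t_2$ and $t_i\cup f$, where $f$ is a unit at $Z$. They show that the resulting map $H^2(F)\to\Z_\ell^7$ is onto. By density, the values of $(\omega,\pi\chi_1,\pi\chi_2)$ span $\Z_\ell^7$. In view of Proposition~\ref{p22}, we may apply Proposition~\ref{p31} to $A\otimes\Q_\ell$. We get $\gamma,\kappa_1,\kappa_2,\eta$. As $\omega$ has integral values and $\kappa_2$ is non-zero on $\ker\kappa_1$, the set $\kappa_1(A)$ is bounded. We rescale so that $\kappa_1(A)=\Z_\ell$, and put $\kappa=\kappa_1|_A$.

For $a,b\in\ker\kappa$, the class $\partial_Y\theta(a,b)$ becomes $\chi_1(a,b)+\omega(a,b)t_2=0$ over $N((t_2))$. If this class is non-zero over $\C(Y)$, then Lemma~\ref{l21} gives $\chi_2(a,b)=0$. So the two bilinear maps $\partial_Y\theta$ and $\chi_2$ on $\ker\kappa$ are never non-zero at the same pair, and one of them vanishes identically. By the last assertion of Proposition~\ref{p31}, it is not $\chi_2$. Hence (1) holds with $\psi a=\partial_Y\theta(e_0,a)$, where $\kappa(e_0)=1$. The image of $\psi$ is dense, because $\partial_Y$ is surjective mod $\ell$.

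Now $\ker\kappa$ is the set of those $a$ for which $\partial_Y\theta(A,a)$ has rank at most $1$. So it does not depend on $Z$, and we may normalize $\kappa_1=\kappa$ for all $Z$. Over $N((t_2))$ we have
\[
\psi a=\gamma\,(\eta(a)+\kappa_2(a)t_2).
\]
Moreover, $\partial_Z(\theta|_Y)=\chi_2=\gamma\,\kappa_2\wedge\eta$ wherever $\theta|_Y$ is defined. This proves (3), and it proves (2) with a constant $c_Z=\gamma^{-1}$ that may depend on $Z$. By the density of the image of $\psi$, some $\partial_Z(\psi a\cup\psi b)$ is non-zero mod $\ell$. Hence $c_Z\in\Z_\ell$.

Finally, let $Z_1\neq Z_2$ pass through a point $P$ of codimension $2$ in $Y$. Let $f_1,f_2$ be local equations and $m>0$ the intersection multiplicity at $P$. Given $n$, choose $a,b\in\ker\kappa$ with $\psi a\equiv f_1$ and $\psi b\equiv f_2$ mod $\ell^n$. Then (G) for $\theta(a,b)|_Y$ reads $(c_{Z_1}-c_{Z_2})m\equiv0$ mod $\ell^n$. So $c_{Z_1}=c_{Z_2}$. Any two prime divisors of $Y$ meet a common hyperplane section, so $c_Z$ is constant.
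\end{proof}

\section{The first cohomology group}\label{s5}

Our goal in this section is Theorem~\ref{t2}. We construct $\sigma$ on countably generated submodules of $A$ and then patch.

Fix a projective embedding of $X$. Let $k\subset\C$ be a countable algebraically closed field over which the embedded variety is defined. A prime divisor of $X$ defined over $k$ will be called a \emph{$k$-divisor}. For a countably generated submodule $B\subset A$, the pair $(B,k)$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $\partial_D\theta$ vanishes on $B\times B$ unless $D$ is a $k$-divisor;
\item[(b)] $\partial_D\theta$ is non-zero mod $\ell$ on $B\times B$ for every $k$-divisor $D$.
\end{itemize}
A class has countably many non-zero residues, and there are countably many $k$-divisors. So, enlarging $k$ and $B$ alternately, we see that every countable subset of $A$ lies in the module $B$ of an admissible pair.

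\begin{proposition}\label{p51}
If $(B,k)$ is admissible, then there are a linear map $\sigma:B\to H^1(F)$ and $c\in\Z_\ell^\times$ such that
\[
\theta(a,b)-c\,\sigma a\cup\sigma b\in T(X)\qquad(a,b\in B).
\]
\end{proposition}

\begin{proof}
Let $Y$ be a hyperplane section whose coefficients are algebraically independent over $k$. Its conjugates under $\mathrm{Aut}(\C/k)$ are Zariski dense among hyperplane sections. Hence (L) holds for this hyperplane and every subvariety of $X$ as in (L) which is defined over $k$. In particular, $D\cap Y$ is a prime divisor of $Y$ for each $k$-divisor $D$. From (P) and (L) we obtain:
\begin{itemize}
\item[(R)] Let $x\in\Br F[\ell^n]$ have residues only along $k$-divisors. Then $x|_Y$ has residues only along the corresponding divisors $D\cap Y$, and $\partial_{D\cap Y}(x|_Y)=0$ if and only if $\partial_Dx=0$.
\end{itemize}
Let $\kappa,\psi,c$ be given by Proposition~\ref{p41} for $Y$.

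First, we show that $\kappa(B)=0$. Otherwise $B=\Z_\ell e\oplus(B\cap\ker\kappa)$ for some $e$. By (a) and Proposition~\ref{p41}(1), the map $\psi$ vanishes on $B\cap\ker\kappa$. By Proposition~\ref{p41}(3), no class $\theta(a,b)|_Y$ with $a,b\in B$ has a non-zero residue. This contradicts (b) and (R).

So $\psi$ is defined on $B$. By (b), (R) and Proposition~\ref{p41}(2), the constant $c$ is a unit and
\begin{equation}\label{e51}
v_{D\cap Y}(\psi B)=\Z_\ell\quad\text{for every $k$-divisor }D.
\end{equation}

Next, let $a\in B$ and let $Z\subset Y$ be a prime divisor contained in no $k$-divisor. We claim that $v_Z(\psi a)=0$. Suppose that it is non-zero mod $\ell^n$, and represent $\psi a$ mod $\ell^n$ by a function $f$ on $Y$. Let $D$ be a general hyperplane section of $X$ defined over $k$, and let $P$ be a generic point of $Z\cap D$. Then $D\cap Y$ is smooth and is not a component of $\mathrm{div}f$. It meets $Z$ transversally at $P$, and $P$ lies on no other component of $\mathrm{div}f$.

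Furthermore, $D$ is the only $k$-divisor through $P$. To see this, let $X_k$ be the model of $X$ over $k$. Spread $Z$ out to an irreducible family $\mathcal Z\subset X_k\times S$, so that $Z$ is the fibre over a $\C$-point lying above the generic point of the $k$-variety $S$. By the choice of $Z$, the projection $\mathcal Z\to X_k$ is dominant. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, the preimage of $D_k$ in $\mathcal Z$ is irreducible, and it dominates $D_k$. The scheme $Z\cap D$ is a flat base change of this preimage. So $P$ lies above the generic point of $D_k$, as required.

By \eqref{e51}, there is $e\in B$ with $v_{D\cap Y}(\psi e)=1$. Put $y=\theta(e,a)|_Y$. Then $\partial_{D\cap Y}y\equiv c\,f|_{D\cap Y}$ mod $\ell^n$, and the order of this class at $P$ is $c\,v_Z(f)\not\equiv0$. By (R), the class $y$ has no residue along any other divisor through $P$. This contradicts (G) and proves the claim.

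Thus $\psi a$ mod $\ell^n$ lies in $H^1(U\cap Y,\Z/\ell^n)$ for an open set $U\subset X$ defined over $k$. By (L), it extends uniquely to $U$. These extensions define a linear map $\sigma:B\to H^1(F)$ with $(\sigma a)|_Y=\psi a$, and $\sigma a$ has residues only along $k$-divisors. By Proposition~\ref{p41}(2) and (R), the class $\theta(a,b)-c\,\sigma a\cup\sigma b$ has no residues.
\end{proof}

The patching rests on the following uniqueness statement.

\begin{lemma}\label{l52}
Let $\sigma,\sigma':B\to H^1(F)$ be linear maps on a $\Z_\ell$-module $B$, and let $c'\in\Z_\ell$. Suppose that all classes $\sigma a\cup\sigma b-c'\sigma'a\cup\sigma'b$ lie in a finitely generated submodule $T\subset H^2(F)$. Suppose also that $v_D(\sigma B)=\Z_\ell$ for a Zariski dense set of hyperplane sections $D$. Then $\sigma=\mu\sigma'$ for some $\mu\in\Z_\ell^\times$.
\end{lemma}

\begin{proof}
Fix $n$ and a finite set $S\subset B$. Choose a non-empty open set $U\subset X$ on which $T$, $\sigma S$ and $\sigma'S$ have no residues mod $\ell^n$. Choose $D$ in the given dense set such that (L) holds for $U$, and choose $e\in B$ with $v_D(\sigma e)=1$. Applying $\partial_D$ to $\sigma e\cup\sigma a-c'\sigma'e\cup\sigma'a$, we get
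\[
(\sigma a)|_D\equiv c'v_D(\sigma'e)\,(\sigma'a)|_D\pmod{\ell^n}\qquad(a\in S).
\]
By (L), there is $\mu\in\Z_\ell$ with $\sigma\equiv\mu\sigma'$ mod $\ell^n$ on $S$. By the compactness of $\Z_\ell$, one $\mu$ works for all $n$ and $S$. It is a unit because $\sigma\not\equiv0$ mod $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
By (b), Lemma~\ref{l52} applies to the maps of Proposition~\ref{p51}. So the pair $(\sigma,c)$ is unique up to replacing it by $(\mu\sigma,\mu^{-2}c)$. We fix it for one admissible pair and normalize it compatibly for all larger ones. This gives $\sigma:A\to H^1(F)$ and a unit $c$ such that $\theta(a,b)-c\,\sigma a\cup\sigma b\in T(X)$ for all $a,b\in A$.

The same construction for $\Phi^{-1}$ gives $\tau:H^1(F)\to H^1(K)$. We apply Lemma~\ref{l52} to the identity and $\sigma\tau$, and then over $K$ to the identity and $\tau\sigma$. Both composites are units times the identity, so $\sigma$ is bijective. Hence there is a bilinear map $\delta:H^1(F)\times H^1(F)\to T(X)$ such that
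\[
c\,f\cup g+\delta(f,g)=\theta(\sigma^{-1}f,\sigma^{-1}g).
\]
These classes are small. We have to prove that $\delta=0$.

By density, it suffices to treat functions $f,g\in F^\times$ with $g$ non-constant. Choose a smooth hyperplane section $Y$ at whose generic point $f,g$ are units, such that $g|_Y$ is non-constant. Since $f$ is a quotient of two uniformizers at $Y$, it is enough to show that $\delta(t,g)=0$ for each uniformizer $t$. Let $k$ be a countable algebraically closed field of definition for $Y$ and $g|_Y$, and let $s\in\C\setminus k$. We have
\[
g/s=(1+g/s)/(1+s/g).
\]
So it is enough to show that $\delta(t,h)=0$ for $h=1+g/s$ and for $h=1+s/g$.

Choose a valuation of $\C$, trivial on $k$ and with residue field $k$, which is positive on $1/s$ in the first case and on $s$ in the second. Extend it to the Gauss valuation of $\C(Y)$ which is trivial on $k(Y)$ and has residue field $k(Y)$. Let $M'$ be the henselization. The function $h|_Y$ has residue $1$, so its class vanishes in $H^1(M')$, although it is non-zero in $H^1(\C(Y))$. Lemma~\ref{l21}, applied to $c\,t\cup h+\delta(t,h)$, shows that $\delta(t,h)|_Y$ vanishes over $M'$.

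Every class in $\Br Y[\ell^n]$ is defined over $k$, by the invariance of \'etale cohomology under extension of algebraically closed fields. The map $\Br k(Y)\to\Br M'$ is injective, because $M'$ is henselian with residue field $k(Y)$. Hence $\delta(t,h)|_Y=0$. Finally, $H^2(X,\Z)/\mathrm{NS}(X)$ embeds in $H^2(X,\mathcal O_X)$, which embeds in $H^2(Y,\mathcal O_Y)$ by Kodaira vanishing. So $T(X)\to T(Y)$ is injective and $\delta(t,h)=0$.
\end{proof}

\section{The field isomorphism}\label{s6}

In this last section, we show that $\sigma$ comes from a field isomorphism. The theorems of \cite{BT1, Pop} do not cover the ground field $\C$, so we give a full argument. We follow the order of steps used in \cite{BT1, BT2, CP}: first the subfields of transcendence degree one, then the multiplicative group, and then the addition. Mixed Hodge structures on $H^1$ are used for a similar purpose in \cite{To2}.

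A \emph{curve subfield} of $F$ is a subfield $L\supset\C$ of transcendence degree $1$ which is algebraically closed in $F$. By inflation and restriction, $H^1(L)$ is the kernel of $H^1(F)\to H^1(F\bar L)$. By Tsen's theorem, the cup product vanishes on $H^1(L)$.

A prime divisor $D$ is \emph{vertical} for $L$ if $v_D$ is non-trivial on $L$. Let $0\neq a\in H^1(L)$. If $D$ is not vertical, then $v_D(a)=0$ and $a|_D\neq0$. If $D$ is vertical and $v_D(a)=0$, then $a|_D=0$.

Let $L_1\neq L_2$ be curve subfields, and take a model on which both define morphisms to curves. The map to the product of the two curves is dominant. So only finitely many prime divisors are vertical for both, while uncountably many are vertical for $L_2$ alone. A class has countably many non-zero residues, and therefore
\begin{equation}\label{e61}
H^1(L_1)\cap H^1(L_2)=0.
\end{equation}

\begin{lemma}\label{l61}
Let $0\neq a\in H^1(F)$. Suppose that $\{b: a\cup b=0\}$ has uncountable image mod $\ell$. Then $a\in H^1(L)$ for a curve subfield $L$.
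\end{lemma}

\begin{proof}
Choose functions $f_n$ representing $a$ mod $\ell^n$, and a countable algebraically closed field $k$ over which $X$ and all $f_n$ are defined. The groups $H^1(U,\Z/\ell)$ are finite. So there are $b$ with $a\cup b=0$ and a prime divisor $D$, not defined over $k$, with $v_D(b)\neq0$. Taking the residue along $D$, we get $a|_D=0$.

After enlarging $k$, we may assume that $D$ is not defined over $k$ but is defined over the function field of a curve $S$ over $k$. It spreads out to a family $\mathcal D\subset X_k\times S$, and $\mathcal D\to X_k$ is dominant and generically finite. Since $f_n$ is an $\ell^n$-th power in $\C(D)$, it is one in $k(\mathcal D)\overline{k(S)}$.

We extend scalars from $k$ to $\C$ and pass to a Galois closure. This gives a finite Galois extension $E/F$ and a curve subfield $L_1\subset E$ such that $a_E\in H^1(L_1)$. The class $a_E$ is non-zero and Galois invariant. By \eqref{e61}, the field $L_1$ is Galois stable, so $L=L_1\cap F$ is a curve subfield of $F$. The class $a$ vanishes over the finite extension $E\bar L$ of $F\bar L$. Hence it vanishes over $F\bar L$.
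\end{proof}

\begin{proposition}\label{p62}
There is a bijection $L\mapsto L'$ between the curve subfields of $K$ and those of $F$ such that $\sigma H^1(L)=H^1(L')$.
\end{proposition}

\begin{proof}
Put $W=\sigma H^1(L)$. Its image mod $\ell$ is uncountable, and the cup product vanishes on it by Theorem~\ref{t2}. By Lemma~\ref{l61}, each element of $W$ comes from a curve subfield. Suppose that non-zero elements $a_1,a_2\in W$ come from distinct curve subfields. For $b\in W$, the equations $b\cup a_i=0$ show that $v_D(b)=0$ unless $D$ is vertical for both. Then $W$ has finite image mod $\ell$, which is false. So $W\subset H^1(L')$ for a single $L'$. The same argument for $\sigma^{-1}$, together with \eqref{e61}, gives the result.
\end{proof}

Put $F_\Q=(F^\times/\C^\times)\otimes\Q$. Taking divisors shows that $F_\Q\otimes\Q_\ell$ injects into $H^1(F)\otimes\Q$.

\begin{proposition}\label{p63}
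There is a multiple $\sigma_0\in\Q_\ell^\times\sigma$ which maps $K_\Q$ into $F_\Q$, and maps $L_\Q$ into $L'_\Q$ for each curve subfield $L$.
\end{proposition}

\begin{proof}
Let $f\in K$ be non-constant. On a smooth projective model where $f$ is a morphism to $\mathbb P^1$, let $g$ be the quotient of two general linear forms. Let $L_1,L_2,L_3$ be the curve subfields containing $f,g,fg$. They are distinct, and $L_2=\C(g)$ by Bertini's theorem. Put
\[
R=\Bigl\{(a_1,a_2,a_3)\in\prod H^1(L_i): a_1+a_2=a_3\Bigr\}.
\]
For $z\in\C^\times$, the hyperplane section $g=z$ meets every fibre of $f$. So it has a component on which $f$ and $fg$ are non-constant. This component is vertical for $L_2$ only, so $a_2$ has no residue at $z$. Hence $a_2\in\Z_\ell\,g$. By \eqref{e61}, the module $R$ is spanned by $(f,g,fg)$.

Thus the corresponding module $R'$ for $L_1',L_2',L_3'$ has rank one. A divisor along which an entry of an element of $R'$ has a residue is vertical for two of the $L_i'$, and there are finitely many such divisors on a suitable model. So there are smooth curves $C_i$ with function fields $L_i'$ and a smooth model $U$ of $F$ mapping to them, such that
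\[
R'=\ker\Bigl(\bigoplus H^1(C_i,\Z_\ell)\to H^1(U,\Z_\ell)\Bigr).
\]
The analogous kernel in rational singular cohomology is a one-dimensional mixed Hodge structure. Its weight is $1$ or $2$, so it has type $(1,1)$. A rational class in the first step of the Hodge filtration of $H^1(C_i)$ is represented by a logarithmic form with rational periods. It is therefore a rational multiple of the class of a unit on $C_i$. Hence $\sigma f=u_ff'$ with $u_f\in\Q_\ell^\times$ and $f'\in L_1'^{\times}$.

If $f_1,f_2$ are linearly independent in $K_\Q$, then so are $f_1',f_2'$ in $F_\Q$. The equation $\sigma(f_1f_2)=\sigma f_1+\sigma f_2$ then shows that $u_{f_1}$ and $u_{f_2}$ are rational multiples of $u_{f_1f_2}$. So all $u_f$ lie in a single coset of $\Q^\times$, and we divide $\sigma$ by one of them.
\end{proof}

We now recover the addition from logarithmic differentials.

\begin{proposition}\label{p64}
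There is a field embedding $j:K\to F$ such that $j(\C)\subset\C$ and $\sigma\in\Q_\ell^\times j_*$.
\end{proposition}

\begin{proof}
Consider the homomorphism
\[
\lambda=d\log\circ\,\sigma_0:K^\times\to\Omega_{F/\C}.
\]
Its kernel is $\C^\times$. For non-constant $x,y$, the forms $\lambda(x),\lambda(y)$ are proportional over $F$ if and only if $x,y$ are algebraically dependent. In particular, $\lambda(x)$ and $\lambda(1-x)$ are proportional, non-zero and distinct. So there is a unique $j(x)\in F\setminus\{0,1\}$ such that
\begin{equation}\label{e62}
j(x)\lambda(x)+(1-j(x))\lambda(1-x)=0.
\end{equation}
Clearly $j(1-x)=1-j(x)$.

Let $x,y$ be algebraically independent. Choose an $F$-linear form $\xi$ on $\Omega_{F/\C}$ with $\xi\lambda(1-x)=\xi\lambda(1-y)=1$. By \eqref{e62}, we have $\xi\lambda(x)=1-j(x)^{-1}$ and $\xi\lambda(y)=1-j(y)^{-1}$. Equation \eqref{e62} for $(1-x)/(1-y)$ gives $\xi\lambda(x-y)=1$. Equation \eqref{e62} for $x/y$ then gives
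\[
j(x/y)\bigl(j(y)^{-1}-j(x)^{-1}\bigr)+\bigl(1-j(x/y)\bigr)j(y)^{-1}=0,
\]
that is,
\begin{equation}\label{e63}
j(x/y)=j(x)/j(y).
\end{equation}

For any $z\in K^\times$, put $j(z)=j(zw)/j(w)$, where $w$ is transcendental over $\C(z)$. By \eqref{e63}, this does not depend on $w$, and it agrees with the old definition when $z\notin\C$. Put $j(0)=0$. Given $x,y\in K$, choose $w$ transcendental over $\C(x,y)$. Then $j(xy)j(w)=j(xyw)=j(x)j(y)j(w)$, so $j$ is multiplicative. Hence $j(w-x)=j(w)j(1-x/w)=j(w)-j(x)$. Computing $j(w-x-y)$ in two ways, we see that $j$ is additive.

Both forms in \eqref{e62} are closed, so $dj(x)\wedge\lambda(x)=0$. Write $d\log j(x)=r(x)\lambda(x)$ with $r(x)\in F$. Comparing $x$, $y$ and $xy$ for algebraically independent $x,y$, we find that $r=r(x)$ does not depend on $x$. A non-zero constant is a quotient of non-constant functions, so $j(\C)\subset\C$. Moreover, $dr\wedge\lambda(x)=0$ for all $x$, so $r\in\C$. Taking residues of the forms gives $r\in\Q$.

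If $r=0$, then $j(x)\in\C$. By \eqref{e62}, the forms $\lambda(x)$ and $\lambda(1-x)$ are then proportional over $\C$, and hence over $\Q$. This is impossible, since $x$ and $1-x$ are independent in $K_\Q$. So $r\neq0$ and $j_*=r\sigma_0$ on $K^\times$. By density, this equation holds on $H^1(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $\iota$ be an embedding of $K$ or $F$ into itself which acts on $H^1$ as a non-zero scalar $r$. Comparing divisors, we get $r\in\Q$ and $d\log\iota(x)=r\,d\log x$. For non-constant $x$, we divide the equation for $1-x$ by that for $x$ and obtain
\[
\iota(x)/(1-\iota(x))=x/(1-x).
\]
So $\iota$ is the identity.

Proposition~\ref{p64} for $\sigma$ and for $\sigma^{-1}$ gives embeddings in both directions. By the preceding remark, they are inverse to each other. So $j$ is an isomorphism and $\sigma\in\Z_\ell^\times j_*$. The map induced by $j$ on $H^2$ sends $a\cup b$ to $\varepsilon\,j_*a\cup j_*b$, where the unit $\varepsilon$ accounts for the action of $j$ on roots of unity. By Theorem~\ref{t2}, there is a unit $u$ with $\Phi=u\,j_*$ on symbols. These generate $\Br K\{\ell\}$.

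For uniqueness, suppose that $K=F$ and that $u\,j_*$ is the identity of $\Br F\{\ell\}$. By Lemma~\ref{l52}, the automorphism $j$ acts on $H^1(F)$ as a scalar. Hence $j$ is the identity, and then $u=1$.
\end{proof}

\end{document}
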